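\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Exponentially many positive solutions]
{Exponentially many positive solutions for nonlinear Schr\"odinger equations in $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of
\[
-\Delta u+V(y)u=u^p,\quad u>0\ \text{ in }\R^N,\quad u\in H^1(\R^N),
\]
where $N\ge2$, $p>1$ is subcritical, and $V$ is a positive potential subject to no symmetry or smallness condition. Suppose that
\[
V(y)=V_0+\frac a{|y|^m}+O\Bigl(\frac1{|y|^{m+\theta}}\Bigr),\qquad V_0,\,a,\,m,\,\theta>0,
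\]
and that either $\theta>1$ or the expansion can be differentiated once. We prove that for large $E$ there are {\bf at least $e^{cE}$ pairwise non-congruent positive solutions} with energy at most $E$. The exponential order is exact in the following sense: at resolution $\delta\ln E$, the peaks of all solutions with energy at most $E$ form between $e^{cE}$ and $e^{CE}$ different patterns.
\end{abstract}

\maketitle

\section{Introduction}

A function $\psi=e^{i\lambda t}u(y)$ with a positive profile $u$ of finite energy is a standing wave of
\[
i\psi_t+\Delta\psi-\tilde V(y)\psi+|\psi|^{p-1}\psi=0
\]
exactly when, with $V=\tilde V+\lambda$,
\begin{equation}\label{eq}
-\Delta u+V(y)u=u^p,\quad u>0\ \text{ in }\R^N,\quad u\in H^1(\R^N).
\end{equation}
Throughout, $N\ge2$, $1<p<\frac{N+2}{N-2}$ ($1<p<\infty$ if $N=2$), and $V$ is bounded and measurable with $\inf V>0$. The energy of $u$ is
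\[
I(u)=\frac12\int_{\R^N}\bigl(|Du|^2+Vu^2\bigr)-\frac1{p+1}\int_{\R^N}u_+^{p+1}.
\]

If $V$ stays below its limit at infinity, concentration compactness gives a least energy solution \cite{L}. If the limit is approached from above, solutions must be sought at higher levels, as in \cite{BLi,BL}. Wei and Yan \cite{WY} discovered that a slowly decaying tail produces infinitely many of them. They considered radial potentials with
\begin{equation}\label{wy}
V(y)=V_0+\frac a{|y|^m}+O\Bigl(\frac1{|y|^{m+\theta}}\Bigr),\qquad V_0,\,a,\,\theta>0,\quad m>1,
\end{equation}
and found, for each large $k$, a solution with $k$ bumps at the vertices of a regular polygon. They conjectured that there are infinitely many solutions without the symmetry, and for all $m>0$.

Cerami, Passaseo and Solimini \cite{CPS}, and then Ao and Wei \cite{AW}, replaced the symmetry by the smallness of $V-V_0$. Del Pino, Wei and Yao \cite{DWY} proved the conjecture when $N=2$, $\min\{1,\frac{p-1}2\}\,m>2$ and $\theta>2$; see also \cite{DS} for the planar case. He, Liu, Wang and Wu \cite{HLWW} recently extended the theorem of \cite{DWY} to $N\ge3$, with the same restrictions on $m$ and $\theta$. Molle and Passaseo \cite{MP} treated slowly decaying potentials that are exponentially close to radial ones. For radial $V$, solutions with two rings of bumps were found in \cite{DM}.

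These works give sequences of solutions indexed by the number of bumps. They leave open how large the solution set is. Lower bounds for the number of solutions of a one-dimensional singularly perturbed problem were given in \cite{FMT}. For \eqref{eq}--\eqref{wy} we know of no lower bound that grows faster than a power of the energy, even for radial $V$, and of no upper bound.

Here we determine the order of growth, under the following condition.

\medskip
(V): There are $V_0,a,m,\theta>0$ such that, for large $|y|$,
\begin{equation}\label{V}
V(y)=V_0+\frac a{|y|^m}+V_1(y)+V_2(y),\qquad
|V_1|+|y||DV_1|+|y||V_2|=O\Bigl(\frac1{|y|^{m+\theta}}\Bigr),
\end{equation}
where $V_1$ is of class $C^1$. (After scaling, we take $V_0=1$.)
\medskip

Two functions are called congruent if they differ by an isometry of $\R^N$.

\begin{theorem}\label{main}
Assume (V). There is $c>0$ such that, for every large $E$, problem \eqref{eq} has at least $e^{cE}$ pairwise non-congruent solutions with $I(u)\le E$.
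\end{theorem}

Solutions may come in continua, as they do when $V$ is radial. An upper bound must therefore count them at some resolution. The \emph{peak set} of a solution is the nonempty compact set
\[
\mathcal P(u)=\bigl\{y:\ u(y)^{p-1}\ge\tfrac12\inf V\bigr\}.
\]
Let $\mathcal N(E,r)$ be the largest number of solutions with $I(u)\le E$ whose peak sets are pairwise at Hausdorff distance greater than $r$. Let $\mathcal N_\infty(E,\varepsilon)$ be the largest number of solutions with $I(u)\le E$ that are pairwise at $L^\infty$ distance greater than $\varepsilon$.

\begin{theorem}\label{sharp}
Assume (V). For all small $\delta,\varepsilon>0$ there are constants $c,C>0$ such that, for every large $E$,
\[
e^{cE}\le\mathcal N(E,\delta\ln E)\le e^{CE},\qquad
e^{cE}\le\mathcal N_\infty(E,\varepsilon)\le e^{CE\ln\ln E}.
\]
\end{theorem}

\begin{remark}
Condition (V) holds if \eqref{wy} holds with any $m>0$ and $\theta>1$. It also holds for any $m,\theta>0$ if \eqref{wy} can be differentiated once. In these cases Theorem~\ref{main} strengthens the conjecture of \cite{WY} from infinitely many to exponentially many solutions, for all $N\ge2$ and all subcritical $p$. We do not treat remainders with $\theta\le1$ and no control of the gradient, not even the radial ones allowed in \cite{WY}.
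\end{remark}

\begin{remark}
For such remainders the upper bounds are false. Let
\[
V=1+a|y|^{-m}+b|y|^{-m-1}\sum_{l=1}^N\cos(\lambda y_l)
\]
near infinity, with $\lambda$ small, and let $U$ be the ground state defined below. The usual reduction with a single bump at $\xi$ gives a reduced energy $F$ with
\[
|\xi|^{m+1}\partial_lF(\xi)=-\frac{am}2\,\frac{\xi_l}{|\xi|}\int U^2-\frac{b\lambda}2\sin(\lambda\xi_l)\int U^2\cos(\lambda y_1)+o(1).
\]
If $b$ is large, $F$ has a local maximum near each distant point of $\frac{2\pi}\lambda\Z^N$. So $\mathcal N(E,r)=\infty$ for all large $E$.
\end{remark}

We now describe the solutions. The building block is the unique positive radial solution $U\in H^1(\R^N)$ of $-\Delta U+U=U^p$. Put $I_0=(\frac12-\frac1{p+1})\int U^{p+1}$. Fix an integer $q\ge3+2/m$. For a large integer $k$, let
\[
M=\Bigl\lfloor\frac k{q+1}\Bigr\rfloor,\qquad n=k-M,\qquad
e_i=\Bigl(\cos\frac{2\pi i}n,\sin\frac{2\pi i}n,0\Bigr)\in\R^N,\quad i\in\Z_n .
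\]
Let $\mathcal J_k$ be the family of subsets of $\Z_n$ obtained by choosing one element from each pair $\{ql,ql+1\}$, $0\le l<M$. It has $2^M$ members. Given $J\in\mathcal J_k$, we place $n$ bumps on a ring and attach a \emph{satellite} to each site of $J$:
\begin{equation}\label{conf}
x_i=Q(Re_i+w_i),\quad i\in\Z_n,\qquad z_j=x_j+Q(Le_j+\eta_j),\quad j\in J.
\end{equation}
Here $Q\in SO(N)$, $w_i,\eta_j\in\R^N$, and the numbers
\[
R=\Bigl(\frac m{2\pi}+o(1)\Bigr)n\ln n,\qquad L=(m+1+o(1))\ln n
\]
are fixed in Section~2. We list these $k$ points as $\xi=(\xi_1,\dots,\xi_k)$ and write
\[
U_i=U(\cdot-\xi_i),\qquad W_\xi=\sum_{i=1}^kU_i.
\]
The lower bounds come from the fact that every choice of $J$ is realized.

\begin{theorem}\label{pattern}
Assume (V). There is $k_0$ such that, for every $k\ge k_0$ and every $J\in\mathcal J_k$, problem \eqref{eq} has a solution $u=W_\xi+\phi$ with $\xi$ of the form \eqref{conf}. As $k\to\infty$, uniformly in $J$,
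\[
\max_i\Bigl(|w_{i+1}-w_i|+\frac{|w_i|}n\Bigr)+\max_j|\eta_j|+\|\phi\|_{L^\infty}\to0,\qquad I(u)=k\bigl(I_0+o(1)\bigr).
\]
\end{theorem}

The mechanism is as follows. The potential pushes each bump outwards with a force $g\approx n^{-m-1}$. The ring resists with a tension $T\approx ng$. A satellite is held by a single ring bump, at the distance where their attraction equals $g$. Moving a satellite by one site is therefore a very small perturbation of the ring, although it changes the solution by a quantity of order one.

There are two difficulties. First, the errors in the reduced equations are smaller than $T$ only by a small power of $n$, and may be much larger than $g$. We use compactly supported constraints, for which the reduced gradient is \emph{exactly} a sum of fluxes of the stress tensor and a potential term. The large errors then occur in equal and opposite pairs, and they do not accumulate along the ring. Second, the reduced energy is indefinite, it is almost invariant under rotations, and we control only its first derivatives. We find its critical points by Wa\.zewski's retract argument \cite{Wa}, in a block defined by $\ell^\infty$ norms.

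The polygon and the use of $k$ as a parameter come from \cite{WY}. The linearization of the balance equations at the polygon, and the variational treatment of the rotations, appear in \cite{DWY,HLWW}. Our constraints are a linear version of the local barycenters of \cite{CPS}. The weighted linear theory follows \cite{LNW,AW}. Balanced networks of bumps were used for sign-changing solutions of autonomous equations in \cite{AMPW}.

Section~2 contains the reduction and the proofs of Theorems~\ref{pattern} and~\ref{main}. The upper bounds are proved in Section~3. The expansion of the reduced gradient and the analysis of the Hessian are left to the appendices.

\section{Proof of the lower bounds}

Constants are independent of $k$, $J$ and $\xi$, and $k$ is always large. We use the following facts \cite{GNN,K,NT}: $U'<0$; $r^{(N-1)/2}e^rU(r)$ has a positive limit; $U'/U\to-1$; and the kernel of $-\Delta+1-pU^{p-1}$ in $H^1(\R^N)$ is spanned by $\partial_1U,\dots,\partial_NU$.

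Let $G$ be the decaying fundamental solution of $-\Delta+1$. It has the same decay as $U$, and $G^{(l)}/G\to(-1)^l$. Since $r^{N-1}(U'G-UG')=\int_r^\infty t^{N-1}U^pG\,dt$, we have $(U/G)'=O(e^{-(p-1)r})$. Hence, for some $\alpha>0$,
\begin{equation}\label{UG}
U=\alpha G\bigl(1+O(e^{-(p-1)r})\bigr),\qquad U'=\alpha G'\bigl(1+O(e^{-(p-1)r})\bigr).
\end{equation}
Set
\[
\Lambda(d)=-\alpha^2G'(d)=e^{-d+O(\ln d)},\qquad \mu=\frac{am}2\int_{\R^N}U^2,\qquad s=\sin\frac\pi n.
\]
Let $\ell$ be the large solution of $\ell^{m+1}\Lambda(\ell)=\frac kn\mu(2s)^m$. Define $R$, $T$, $g$ and the large number $L$ by
\[
\ell=2sR,\qquad T=\Lambda(\ell),\qquad g=\mu R^{-m-1}=\Lambda(L).
\]
Then
\begin{equation}\label{balance}
2sT=\frac kn\,g,\qquad \ell=(m+o(1))\ln n,\qquad L=(m+1+o(1))\ln n .
\end{equation}

We describe $w=(w_i)\in(\R^N)^n$ by the linear coordinates
\[
\omega_i=w_{i+1}-w_i+\frac{\bar w}n,\qquad \bar w=\frac1n\sum_iw_i,
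\]
and write $|\omega|_t$ for the $\ell^t$ norm of $(|\omega_i|)_i$. The mean of $\omega$ is $\bar w/n$, so $w\mapsto\omega$ is invertible, and
\begin{equation}\label{coord}
\max_i|w_{i+1}-w_i|\le2|\omega|_\infty,\qquad \sum_i|w_{i+1}-w_i|\le2|\omega|_1,\qquad \max_i|w_i|\le3|\omega|_1.
\end{equation}
A configuration \eqref{conf} is \emph{admissible} if $|\omega|_\infty<1$ and $\max_j|\eta_j|<1$. For each $J$, the admissible configurations form an open subset of $(\R^N)^k$. The pairs $\{x_i,x_{i+1}\}$ and $\{x_j,z_j\}$ are called \emph{links}.

For admissible $\xi$, all points satisfy $|\xi_i|=(1+o(1))R$, and the links have length $\ell+O(1)$ or $L+O(1)$. Also $|x_i-x_{i+t}|\ge\ell|t|/2$ for $|t|\le n/2$. Translate any $x_i$ to the origin, apply an orthogonal map, and divide by $\ln n$. Along subsequences, the configurations then converge locally to a comb
\begin{equation}\label{comb}
\{(tm,0,0):t\in\Z\}\cup\{(tm,m+1,0):t\in J_\infty\},
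\end{equation}
where distinct elements of $J_\infty$ differ by at least $q-1\ge2(m+1)/m$.

Let $\Omega_i=\{y:|y-\xi_i|\le|y-\xi_j|\text{ for all }j\}$. Put
\[
\sigma_0=\frac m4\min\{1,p-1\},\qquad \gamma=\min\Bigl\{\frac14,\frac12\sqrt{\inf V}\Bigr\}.
\]
With the constant $\beta=\beta(m)$ of Lemma~\ref{geom}, fix $\kappa\in(\frac12,1)$ such that
\begin{equation}\label{kappa}
\kappa(1+\beta)>1,\qquad(1-\kappa)(m+1)\le\sigma_0 .
\end{equation}
We use the weight and the norm
\[
\rho(y)=\sum_{i=1}^ke^{-\kappa|y-\xi_i|}+e^{-\sqrt R-\gamma|y|},\qquad\|f\|_*=\sup\frac{|f|}\rho .
\]
Since the points are separated,
\begin{equation}\label{cell}
\rho(y)\le C(1+|y-\xi_i|)^Ne^{-\kappa|y-\xi_i|}+e^{-\sqrt R-\gamma|y|}\qquad\text{in }\Omega_i.
\end{equation}
In particular $W_\xi\le C\rho\le C$.

For $t>0$ we have $-\Delta e^{-t|y|}\ge-t^2e^{-t|y|}$ weakly. Moreover, $V\ge1$ for $|y|\ge R/2$, while for $|y|<R/2$ the sum in $\rho$ is negligible compared with the last term. Therefore $(-\Delta+V)\rho\ge c_*\rho$ for some $c_*>0$, and by the maximum principle
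\begin{equation}\label{res}
\|(-\Delta+V)^{-1}f\|_*\le c_*^{-1}\|f\|_*.
\end{equation}
The space $\mathcal X$ of continuous functions with finite norm $\|\cdot\|_*$ consists of those that are $O(e^{-\gamma|y|})$. It does not depend on $\xi$.

Fix $0\le\chi\in C_0^\infty(0,1)$, $\chi\not\equiv0$, and let $Z(y)=\chi(|y|)y$ and $Z_i=Z(\cdot-\xi_i)$. Then
\begin{equation}\label{Z}
\int UZ=0,\qquad\int Z\otimes DU=-b_0\Id,\quad b_0>0.
\end{equation}

\begin{lemma}\label{linear}
Let $\xi$ be admissible, $\|f\|_*<\infty$ and $b_1,\dots,b_k\in\R^N$. There are unique $\phi\in\mathcal X$ and $c_1,\dots,c_k\in\R^N$ such that
\[
-\Delta\phi+V\phi-pW_\xi^{p-1}\phi=f+\sum_ic_i\cdot Z_i,\qquad\int\phi Z_i=b_i\quad(1\le i\le k).
\]
They satisfy $\|\phi\|_*+\max|c_i|\le C(\|f\|_*+\max|b_i|)$.
\end{lemma}

\begin{proof}
Suppose that the estimate fails along a sequence $k\to\infty$. Normalize so that $\|\phi\|_*+\max|c_i|=1$ and $\|f\|_*+\max|b_i|\to0$. Take any sequence of indices $i=i(k)$. Along a subsequence, $c_i\to c$ and $\phi(\cdot+\xi_i)\to\phi_\infty$ in $C^1_{loc}$, where
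\[
-\Delta\phi_\infty+\phi_\infty-pU^{p-1}\phi_\infty=c\cdot Z,\qquad\int\phi_\infty Z=0,\qquad|\phi_\infty|\le e^{-\kappa|y|}.
\]
Testing with $DU$ and using \eqref{Z} gives $c=0$. Nondegeneracy and \eqref{Z} then give $\phi_\infty=0$.

Hence $\max|c_i|\to0$, and $\phi\to0$ uniformly on $\bigcup_iB_K(\xi_i)$ for each fixed $K$. Choose $K$ so that $pW_\xi^{p-1}\le c_*/2$ outside these balls. Then $\|pW_\xi^{p-1}\phi\|_*\le c_*/2+o(1)$. By \eqref{res}, $\|\phi\|_*\le\frac12+o(1)$, a contradiction.

For fixed $k$, the map $\phi\mapsto(-\Delta+V)^{-1}(W_\xi^{p-1}\phi)$ is compact on $\mathcal X$. Indeed, the image of the unit ball is bounded in $C^1$, and is uniformly $O(e^{-\gamma'|y|})$ for some $\gamma'>\gamma$. Existence now follows from the Fredholm alternative.
\end{proof}

\begin{proposition}\label{reduction}
There is a $C^1$ map $\xi\mapsto(u_\xi,c_1,\dots,c_k)$ on the admissible set such that $u=u_\xi\in\mathcal X\cap H^1(\R^N)$ solves
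\begin{equation}\label{proj}
-\Delta u+Vu-u_+^p=\sum_ic_i\cdot Z_i,\qquad\int uZ_i=0\quad(1\le i\le k),
\end{equation}
and
\begin{equation}\label{phi}
|u-W_\xi|+|D(u-W_\xi)|\le Cn^{-\sigma_0}\rho .
\end{equation}
The function $F(\xi)=I(u_\xi)$ is of class $C^2$, and
\begin{equation}\label{grad}
D_{\xi_i}F=-\int_{\R^N}(c_i\cdot Z_i)\,Du_\xi .
\end{equation}
If $\xi$ is a critical point of $F$, then $u_\xi$ solves \eqref{eq}.
\end{proposition}

\begin{proof}
Write $W=W_\xi$ and $u=W+\phi$. Then \eqref{proj} is the problem of Lemma~\ref{linear} with $b_i=-\sum_{j\ne i}\int U_jZ_i$ and $f=\mathcal E+\mathcal Q(\phi)$, where
\[
\mathcal E=(1-V)W+W^p-\sum_iU_i^p,\qquad\mathcal Q(\phi)=(W+\phi)_+^p-W^p-pW^{p-1}\phi .
\]
We have $|V-1|\le n^{-m+o(1)}$ for $|y|\ge R/2$, and $W\le e^{-cR}\rho$ for $|y|<R/2$. In $\Omega_i$,
\[
W-U_i\le C\sum_{j\ne i}e^{-|\xi_i-\xi_j|/2}\le n^{-m/2+o(1)},
\]
and
\[
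0\le W^p-\sum_jU_j^p\le pW^{p-1}(W-U_i)\le CW(W-U_i)^{\min\{1,p-1\}}.
\]
Thus $\|\mathcal E\|_*+\max|b_i|\le n^{-2\sigma_0+o(1)}$. On the ball $\|\phi\|_*\le n^{-\sigma_0}$, the Lipschitz constant of $\mathcal Q$ is $o(1)$. By the contraction principle there is a unique solution in this ball, and $\|\phi\|_*+\max|c_i|\le n^{-2\sigma_0+o(1)}$. Since $\rho$ changes by a bounded factor on unit balls, interior estimates give \eqref{phi}.

The map $u\mapsto u_+^p$ is $C^1$ on $\mathcal X$, and $\|u_+^{p-1}-W^{p-1}\|_{L^\infty}=o(1)$. So the linearization of \eqref{proj} in $(u,c)$ is invertible, by Lemma~\ref{linear}. The implicit function theorem and the uniqueness above show that $(u_\xi,c)$ is $C^1$ in $\xi$. By the equation, $u_\xi$ is also $C^1$ with values in $H^1$.

Let $\partial$ denote the derivative with respect to the $l$-th coordinate of $\xi_i$. Differentiating the constraints gives
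\[
\int Z_j\,\partial u_\xi=\delta_{ij}\int u_\xi\,\partial_lZ_i=-\delta_{ij}\int Z_i\,\partial_lu_\xi .
\]
Since $\partial F=\sum_jc_j\cdot\int Z_j\,\partial u_\xi$, this proves \eqref{grad}. The right side of \eqref{grad} equals $\int u_\xi D(c_i\cdot Z_i)$, which is $C^1$ in $\xi$.

Finally, by \eqref{Z} and \eqref{phi}, $D_{\xi_i}F=(b_0\Id+o(1))c_i$. So all $c_i$ vanish at a critical point. Then $u_\xi\not\equiv0$ solves $-\Delta u+Vu=u_+^p$, and it is positive by the maximum principle.
\end{proof}

We now study $\mathcal F(Q,\omega,\eta)=F(\xi)$. Its model is the energy of a ring on which the weight of the satellites has been spread evenly:
\[
F_0(w)=\sum_{i\in\Z_n}\Bigl(-\alpha^2G(|\tilde x_{i+1}-\tilde x_i|)+\frac kn\,\frac\mu m\,|\tilde x_i|^{-m}\Bigr),\qquad\tilde x_i=Re_i+w_i .
\]
The gradient of $F_0$ with respect to $w_i$ at $w=0$ is $(2sT-\frac kng)e_i$, which vanishes by \eqref{balance}. Define symmetric matrices $A$ and $A_j$ by
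\begin{equation}\label{A}
D^2F_0(0)[w,w]=\frac T\ell\langle A\omega,\omega\rangle,\qquad
A_j=\Id-\Bigl(1-\frac{L\Lambda'(L)}{\Lambda(L)}\Bigr)e_j\otimes e_j .
\end{equation}
The eigenvalues of $A_j$ are $1$ and $-(1+o(1))L$. Let $\sigma\in(0,1)$ be the constant of Proposition~\ref{force}.

\begin{lemma}\label{expand}
On the admissible set,
\begin{align*}
D_\omega\mathcal F&=\frac T\ell(A\omega+r),&|r|_\infty&\le C\ell\bigl(n^{-\sigma}+|\omega|_\infty^2\bigr),\\
D_{\eta_j}\mathcal F&=\frac gL(A_j\eta_j+r_j),&|r_j|&\le CL\bigl(n^{-\sigma}+|\omega|_\infty+|\eta_j|^2\bigr).
\end{align*}
\end{lemma}

\begin{proof}
We have $D_{\eta_j}\mathcal F=Q^{-1}D_{z_j}F$. By Proposition~\ref{force} and \eqref{coord}, this equals
\[
\Lambda(|Le_j+\eta_j|)\frac{Le_j+\eta_j}{|Le_j+\eta_j|}-ge_j+O\bigl(g(n^{-\sigma}+|\omega|_\infty)\bigr).
\]
Taylor's formula gives the second assertion.

Let $v$ be a variation of $w$, with coordinates $\omega'$. It moves $x_j$ and $z_j$ together, so the two fluxes across the link $\{x_j,z_j\}$ cancel exactly. The fluxes along the ring can be summed by parts. Put $\lambda_i=2$ for $i\in J$, $\lambda_i=1$ otherwise, and $f_i=\mu\tilde x_i|\tilde x_i|^{-m-2}$. Proposition~\ref{force} gives
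\begin{align*}
\langle D_\omega\mathcal F,\omega'\rangle={}&\sum_i\Lambda(|\tilde x_{i+1}-\tilde x_i|)\frac{\tilde x_{i+1}-\tilde x_i}{|\tilde x_{i+1}-\tilde x_i|}\cdot(v_{i+1}-v_i)-\sum_i\lambda_if_i\cdot v_i\\
&+O\Bigl(n^{-\sigma}\sum_i\bigl(T|v_{i+1}-v_i|+g|v_i|\bigr)\Bigr).
\end{align*}
By \eqref{coord} and $ng\le CT$, the error is $O(n^{-\sigma}T|\omega'|_1)$.

An arc of $t$ sites contains $t/q+O(1)$ elements of $J$, and $M/n=1/q+O(1/n)$. So the sums of $\lambda_i-k/n$ over arcs are bounded, and the sum over $\Z_n$ is zero. Also $|f_i|\le Cg$ and $|f_{i+1}-f_i|\le Cg/n$. Summation by parts yields
\[
\Bigl|\sum_i\Bigl(\lambda_i-\frac kn\Bigr)f_i\cdot v_i\Bigr|\le Cg\sum_i\Bigl(|v_{i+1}-v_i|+\frac{|v_i|}n\Bigr)\le\frac{CT}n|\omega'|_1 .
\]
Hence $\langle D_\omega\mathcal F,\omega'\rangle=DF_0(w)[v]+O(n^{-\sigma}T|\omega'|_1)$, uniformly in $J$.

The third derivatives of the two kinds of terms in $F_0$ are $O(T)$ and $O(gR^{-2})$. By \eqref{coord} again,
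\[
DF_0(w)[v]=D^2F_0(0)[w,v]+O\bigl(T|\omega|_\infty^2|\omega'|_1\bigr).
\]
As $\omega'$ is arbitrary, the first assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pattern}]
Let $H=(\ker A)^\perp$ and $h=n^{-\sigma/2}$. On $\mathbb E=H\times(\R^N)^J$ consider the norm and the symmetric operator
\[
\|X\|=\max\Bigl\{\frac{|\omega|_\infty}h,\ \max_j\frac{|\eta_j|}{\sqrt h}\Bigr\},\quad X=(\omega,\eta),
\qquad\mathcal A=\frac T\ell A\oplus\bigoplus_{j\in J}\frac gLA_j .
\]
The operator $\mathcal A$ is invertible on $\mathbb E$. Write $X=X_++X_-$ according to its positive and negative subspaces $\mathbb E_\pm$. Restrict $\mathcal F$ to $SO(N)\times\{\|X_\pm\|\le2\}$, and define the $C^1$ map $Y=Y(Q,X)\in\mathbb E$ by
\[
D_X\mathcal F=\mathcal A(X+Y).
\]
By Lemmas~\ref{expand} and~\ref{hessian}, the $\omega$-components of $Y_\pm$ are $O(\ell^3h^2)$ in $\ell^\infty$, and their $\eta_j$-components are $O(Lh)$. Therefore $\|Y_\pm\|\le\frac12$.

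Consider the flow
\[
\dot Q=-D_Q\mathcal F,\qquad\dot X_+=-(X_++Y_+),\qquad\dot X_-=X_-+Y_- ,
\]
where $SO(N)$ carries any Riemannian metric. Along it,
\begin{equation}\label{lyap}
\frac d{dt}\mathcal F=-|D_Q\mathcal F|^2-\bigl\langle|\mathcal A|(X+Y),X+Y\bigr\rangle .
\end{equation}
Start from $Q=\Id$, $X_+=0$, and $X_-$ in the closed unit ball of $\mathbb E_-$. As long as the orbit is defined, variation of constants gives
\[
\|X_+(t)\|\le\tfrac12,\qquad\|X_-(t+t')\|-\tfrac12\ge e^{t'}\bigl(\|X_-(t)\|-\tfrac12\bigr)\quad(t'\ge0).
\]
So an orbit that reaches $\|X_-\|=1$ crosses this set at once. If all these orbits reached it, the hitting time would be continuous. We would then obtain a retraction of the unit ball of $\mathbb E_-$ onto its boundary, which is impossible. Hence some orbit stays in the compact set $SO(N)\times\{\|X_\pm\|\le1\}$ for all $t\ge0$. By \eqref{lyap}, it accumulates at a point where $D_Q\mathcal F=0$ and $D_X\mathcal F=0$.

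We claim that the corresponding $\xi$ is a critical point of $F$. There $D_{z_j}F=0$ for all $j\in J$. The full gradient $D_\omega\mathcal F$ is orthogonal to $H$. It is also orthogonal to the infinitesimal rotations $v_i=B\tilde x_i$, $B\in\mathfrak{so}(N)$. These have coordinates $\omega'_i=B(\ell\tau_i+\omega_i)$, where $\tau_i=(e_{i+1}-e_i)/(2s)$.

Let $B$ range over the $(2N-3)$-dimensional space of skew matrices whose lower $(N-2)\times(N-2)$ block vanishes. By Lemma~\ref{hessian}, $(B\ell\tau_i)_i$ then ranges over $\ker A$. Its $\ell^2$ norm is at least $c\ell\sqrt n|B|$, whereas that of $(B\omega_i)_i$ is at most $\sqrt n|B|$. So the orthogonal projections of the vectors $\omega'$ fill $\ker A$. Therefore $D_\omega\mathcal F=0$, and the claim follows.

By Proposition~\ref{reduction}, $u=u_\xi$ solves \eqref{eq}. The bounds on $w$, $\eta$ and $\phi$ follow from $\|X\|\le2$, \eqref{coord} and \eqref{phi}. By \eqref{cell} and dominated convergence, $\int_{\Omega_i}u^{p+1}=\int U^{p+1}+o(1)$ uniformly in $i$. Thus $I(u)=(\frac12-\frac1{p+1})\int u^{p+1}=k(I_0+o(1))$.
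\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and of the lower bounds in Theorem~\ref{sharp}]
Given a large $E$, take $k=\lfloor E/(2I_0)\rfloor$. All the solutions of Theorem~\ref{pattern} then have energy at most $E$, and $\ln E=(1+o(1))\ln n$. The dihedral group of $\Z_n$ has $2n$ elements. So we can select at least $2^M/(2n)\ge e^{cE}$ members of $\mathcal J_k$, no two of which are related by a dihedral map.

Let $\xi,\xi'$ be the configurations obtained for $J,J'$. Suppose that, after an isometry, they are within Hausdorff distance $\delta_0\ln n$, where $\delta_0=\delta_0(m)$ is small. Then there is a bijection between them that changes distances by at most $2\delta_0\ln n$. By \eqref{comb}, up to errors $o(\ln n)$:
\begin{itemize}
\item consecutive ring points are at distance $m\ln n$, and all other pairs are at distance at least $\min\{2m,m+1\}\ln n$;
\item $z_j$ is at distance $(m+1)\ln n$ from $x_j$, and at distance at least $\sqrt{m^2+(m+1)^2}\,\ln n$ from all other points.
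\end{itemize}
So the bijection is a dihedral map on the ring, and it carries $J$ to $J'$. Consequently, the selected configurations are pairwise at Hausdorff distance greater than $\delta_0\ln n$, even after isometries.

Since $U(0)^{p-1}\ge1\ge\inf V$, \eqref{phi} shows that both $\mathcal P(u_\xi)$ and $\{u_\xi\ge U(0)/2\}$ contain $\xi$ and lie within a bounded distance of $\xi$. Hence, even after isometries, the selected solutions have peak sets at distance greater than $\frac{\delta_0}2\ln E$, and differ by more than $U(0)/4$ in $L^\infty$.
\end{proof}

\section{Proof of the upper bounds}

Extend $1+a|y|^{-m}+V_1$ from a neighbourhood of infinity to a $C^1$ function $V_*$ on $\R^N$, and set $V_2=V-V_*$ everywhere. The stress tensor of $u$ is
\[
S=Du\otimes Du-\Bigl(\frac12|Du|^2+\frac12V_*u^2-\frac1{p+1}u_+^{p+1}\Bigr)\Id .
\]
If $-\Delta u+Vu-u_+^p=f$ with $u,f$ bounded, then $u\in W^{2,t}_{loc}$ for all $t<\infty$, and
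\begin{equation}\label{stress}
\Div S=-f\,Du+V_2\,u\,Du-\tfrac12u^2DV_* .
\end{equation}

Every solution of \eqref{eq} is bounded and tends to zero at infinity. The bound is uniform over all solutions. Otherwise, blowing up at maximum points would give a positive solution of $-\Delta v=v^p$ in $\R^N$, and there is none for subcritical $p$ (see \cite{GS}; for $N=2$, positive superharmonic functions are constant). By elliptic estimates, all solutions are uniformly bounded in $C^1(\R^N)$.

Fix $\varepsilon>0$ with $\varepsilon^{p-1}\le\frac12\inf V$. Constants in this section may depend on $\varepsilon$. Let $u$ be a solution with $I(u)\le E$. Let $X$ be a maximal subset of $\{u\ge\varepsilon\}$ with mutual distances at least $1$. By the $C^1$ bound, the integrals of $u^2$ and $u^{p+1}$ over $B_{1/2}(x)$ are at least $c$ for each $x\in X$. Hence $\#X\le CE$.

Outside $\bigcup_{x\in X}B_1(x)$ we have $\Delta u\ge\frac12(\inf V)u$. Comparison with $C\sum_{x\in X}e^{-\gamma|y-x|}$ and interior estimates give
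\begin{equation}\label{decay}
u^2+|Du|^2\le Ce^{-\gamma\dist(y,X)}.
\end{equation}
For $\lambda>0$, join two points of $X$ if their distance is at most $\lambda$. We call the components of this graph $\lambda$-clusters. The next lemma says that a cluster far from the origin must be large.

\begin{lemma}\label{cluster}
There are $K_1,K_2$ with the following property. If $t\ge2$, $X\subset\overline{B_t(0)}$ and $\lambda=K_1\ln t$, then every $\lambda$-cluster $Y$ satisfies $\max_{x\in Y}|x|\le K_2\lambda\,\#Y$.
\end{lemma}

\begin{proof}
We take $K_1\ge4$. Suppose that $x\in Y$ and $|x|>K_2\lambda\,\#Y$. Let $\zeta$ be a cutoff with $0\le\zeta\le1$ and $|D\zeta|\le C$, equal to $1$ where $\dist(y,Y)\le\lambda/4$ and to $0$ where $\dist(y,Y)\ge\lambda/2$. Its support lies in $B_{|x|/K_2}(x)$, and $\dist(y,X)=\dist(y,Y)$ on it. If $K_2$ is large, (V) gives on this support
\[
-DV_*\cdot\frac x{|x|}\ge c|x|^{-m-1},\qquad|V_2|\le C|x|^{-m-1-\theta}.
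\]
Multiply \eqref{stress}, with $f=0$, by $\zeta x/|x|$ and integrate. By \eqref{decay},
\[
\#Y\,|x|^{-m-1}\bigl(c-C|x|^{-\theta}\bigr)\le\int|S||D\zeta|\le C\,\#Y\,e^{-\gamma\lambda/8}.
\]
For $K_2$ large this implies $t^{-m-1}\le Ct^{-\gamma K_1/8}$, with $C$ independent of $K_1$. This is false for all $t\ge2$ if $K_1$ is large.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{sharp}]
Lemma~\ref{cluster} with $t=\max\{2,\max_X|x|\}$ gives $t\le CE\ln t$. So $t\le E^2$ for large $E$. Apply the lemma again with $t=E^2$ and $\lambda=2K_1\ln E$.

Each cluster $Y$ can be reached from the origin in at most $K_2\#Y+1$ steps of length at most $\lambda$. It can be toured, along a spanning tree, in $2\#Y$ such steps. Hence $X$ is contained in a walk
\[
y_0=0,\ y_1,\dots,y_K,\qquad|y_{l+1}-y_l|\le\lambda,\qquad K=\lceil CE\rceil .
\]
For $0<r\le\lambda$, round each $y_l$ to a nearest point $y_l'$ of $r\Z^N$. The number of possible rounded walks is at most $(C\lambda/r)^{NK}$.

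To bound $\mathcal N$, take $\varepsilon^{p-1}=\frac12\inf V$ and $r=\delta\ln E/(4\sqrt N)$. Record the rounded walk and the set $\{l:y_l\in X\}$. There are at most $(C/\delta)^{CE}$ records. Two solutions with the same record have peak sets within distance $2+\frac\delta2\ln E\le\delta\ln E$. Thus $\mathcal N(E,\delta\ln E)\le(C/\delta)^{CE}$.

To bound $\mathcal N_\infty(E,\varepsilon)$, take $r=1$. Outside the balls $B_{1+\sqrt N}(y_l')$ we have $0<u<\varepsilon$. By the $C^1$ bound, the restrictions of all solutions to any one such ball can be divided into at most $C$ classes of $L^\infty$ diameter at most $\varepsilon$. Record the rounded walk and the class in each ball. Two solutions with the same record differ by at most $\varepsilon$. Thus $\mathcal N_\infty(E,\varepsilon)\le(C\ln E)^{CE}$.
\end{proof}

\appendix

\section{Expansion of the reduced gradient}

Let $\xi$ be admissible. Write $i\sim j$ if $\{\xi_i,\xi_j\}$ is a link, and put $d_{ij}=|\xi_i-\xi_j|$. The common face $\Gamma_{ij}=\Omega_i\cap\Omega_j$ lies in the bisecting hyperplane $\Sigma_{ij}$ of $\xi_i$ and $\xi_j$.

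\begin{lemma}\label{geom}
There is $\beta\in(0,1)$, depending only on $m$, such that the following hold.
\begin{itemize}
\item[(i)] If $i\sim j$, then the disc
\[
\Sigma^0_{ij}=\bigl\{y\in\Sigma_{ij}:|y-\xi_i|\le(1+\beta)d_{ij}/2\bigr\}
\]
is at distance at least $(1+\beta)d_{ij}/2$ from every $\xi_l$ with $l\ne i,j$. In particular $\Sigma^0_{ij}\subset\Gamma_{ij}$.
\item[(ii)] If $i\ne j$ and $i\not\sim j$, then $|y-\xi_i|\ge(1+\beta)L/2$ on $\Gamma_{ij}$.
\end{itemize}
\end{lemma}

\begin{proof}
We pass to the limit \eqref{comb}. The midpoint of a link of length $m$ is at distance at least $\min\{3m/2,m+1\}>m/2$ from the other points. For a link of length $m+1$, this distance is at least $\sqrt{m^2+(m+1)^2/4}>(m+1)/2$. The radius of $\Sigma^0_{ij}$ is $\frac12d_{ij}\sqrt{2\beta+\beta^2}$. So (i) holds for small $\beta$.

If one of the two points in (ii) is a satellite, then $d_{ij}\ge(\sqrt{m^2+(m+1)^2}+o(1))\ln n$, which is at least $(1+\beta)L$ for small $\beta$. Suppose that both are ring points, and that $y\in\Gamma_{ij}$ satisfies $|y-\xi_i|\le L$. In the limit, they are non-consecutive points of the line in \eqref{comb}, at the same distance from the limit of $y$. A point of the comb between them is strictly closer, which contradicts $y\in\Gamma_{ij}$.
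\end{proof}

\begin{proposition}\label{force}
There is $\sigma\in(0,1)$ such that, for all admissible $\xi$,
\[
D_{\xi_i}F=\sum_{j\sim i}\Phi_{ij}-\mu\frac{\xi_i}{|\xi_i|^{m+2}}+O(n^{-\sigma}g),
\]
where
\[
\Phi_{ji}=-\Phi_{ij},\qquad\Phi_{ij}=\Lambda(d_{ij})\Bigl(\frac{\xi_i-\xi_j}{d_{ij}}+O(n^{-\sigma})\Bigr).
\]
\end{proposition}

\begin{proof}
The constant $\sigma>0$ may decrease from line to line. Let $u=u_\xi$, and let $\nu$ be the outer normal of $\Omega_i$. This cell contains the support of $Z_i$ and meets no other support. So \eqref{grad} and \eqref{stress} give the exact identity
\begin{equation}\label{exact}
D_{\xi_i}F=\int_{\partial\Omega_i}S\nu+\int_{\Omega_i}\Bigl(\frac12u^2DV_*-V_2\,u\,Du\Bigr).
\end{equation}
Define $\Phi_{ij}=\int_{\Gamma_{ij}}S\nu$ for $i\sim j$. Clearly $\Phi_{ji}=-\Phi_{ij}$. By \eqref{phi}, $|u|+|Du|\le C\rho$ and $|S|\le C\rho^2$.

\emph{The volume term.} In $B_{\ell/3}(\xi_i)\subset\Omega_i$ we have
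\[
u=U_i+O(n^{-\sigma}),\qquad DV_*=-am\frac{\xi_i}{|\xi_i|^{m+2}}+O(n^{-\sigma}g),\qquad V_2=O(n^{-\sigma}g).
\]
This ball has volume $n^{o(1)}$, so it contributes $-\mu\xi_i|\xi_i|^{-m-2}+O(n^{-\sigma}g)$. By \eqref{cell}, the integral of $\rho^2$ over the rest of $\Omega_i$ is $O(n^{-\sigma})$. Where $|y|\ge R/2$ we have $|DV_*|+|V_2|\le Cg$. The region $|y|<R/2$ contributes $O(e^{-\sqrt R})$. So the rest of $\Omega_i$ contributes $O(n^{-\sigma}g)$.

\emph{The remote parts of the boundary.} Since $\Omega_i$ is convex, the area of $\partial\Omega_i$ inside any ball of radius $t$ is at most $Ct^{N-1}$. By \eqref{cell} and \eqref{kappa}, for $d$ comparable to $\ln n$,
\begin{equation}\label{remote}
\int_{\partial\Omega_i\cap\{|y-\xi_i|\ge(1+\beta)d/2\}}|S|\le n^{o(1)}e^{-\kappa(1+\beta)d}+Ce^{-2\sqrt R}\le Cn^{-\sigma}\Lambda(d).
\end{equation}
Take $d=L$. By Lemma~\ref{geom}(ii), the faces with $j\not\sim i$ together contribute $O(n^{-\sigma}g)$ to \eqref{exact}. For $j\sim i$, take $d=d_{ij}$. Then $\Gamma_{ij}\setminus\Sigma^0_{ij}$ contributes $O(n^{-\sigma}\Lambda(d_{ij}))$ to $\Phi_{ij}$.

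\emph{The central discs.} Let $i\sim j$ and $d=d_{ij}$. Put $v_l=\alpha G(\cdot-\xi_l)$ and $v=v_i+v_j$. On $\Sigma^0_{ij}$, by \eqref{phi}, Lemma~\ref{geom}(i), \eqref{UG} and \eqref{kappa},
\[
|u-v|+|D(u-v)|\le n^{o(1)}e^{-d/2}\bigl(n^{-\sigma_0}e^{(1-\kappa)d/2}+e^{-\beta d/2}+e^{-(p-1)d/2}\bigr)\le n^{-\sigma}e^{-d/2}.
\]
There we also have $|v|+|Dv|\le Ce^{-d/2}$ and $|V_*-1|+|u|^{p-1}\le n^{-\sigma}$. Hence
\[
S=S_0(v)+O(n^{-\sigma}e^{-d}),\qquad S_0(v)=Dv\otimes Dv-\tfrac12\bigl(|Dv|^2+v^2\bigr)\Id .
\]
The disc has area $n^{o(1)}$, and the integral of $|S_0(v)|$ over $\Sigma_{ij}\setminus\Sigma^0_{ij}$ is at most $n^{o(1)}e^{-(1+\beta)d}$. Therefore
\[
\Phi_{ij}=\int_{\Sigma_{ij}}S_0(v)\nu+O(n^{-\sigma}\Lambda(d)).
\]
Each of $S_0(v_i)$ and $S_0(v_j)$ is divergence free on one side of $\Sigma_{ij}$, so it has zero flux through $\Sigma_{ij}$. The cross term $S_0(v)-S_0(v_i)-S_0(v_j)$ has distributional divergence
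\[
(\Delta v_i-v_i)Dv_j+(\Delta v_j-v_j)Dv_i=-\alpha\,\delta_{\xi_i}Dv_j-\alpha\,\delta_{\xi_j}Dv_i .
\]
Integrating over the half-space that contains $\xi_i$, we obtain
\[
\int_{\Sigma_{ij}}S_0(v)\nu=-\alpha Dv_j(\xi_i)=\Lambda(d)\frac{\xi_i-\xi_j}d .\qedhere
\]
\end{proof}

\section{The Hessian at the polygon}

Let $A$ be the matrix in \eqref{A}, and let $\Pi_\pm$ be the orthogonal projections onto its positive and negative subspaces. Recall that $\tau_i=(e_{i+1}-e_i)/(2s)$.

\begin{lemma}\label{hessian}
The kernel of $A$ is $\{(B\tau_i)_i:B\in\mathfrak{so}(N)\}$, and it has dimension $2N-3$. Moreover,
\[
|A^{-1}\Pi_\pm f|_\infty\le C\ell^2|f|_\infty\qquad\text{for all }f\in(\R^N)^n,
\]
where $A^{-1}$ is the inverse of $A$ on $(\ker A)^\perp$.
\end{lemma}

\begin{proof}
Put $\Theta=-\ell\Lambda'(\ell)/\Lambda(\ell)=(1+o(1))\ell$ and $\nabla w_i=w_{i+1}-w_i$. By \eqref{balance}, $\frac kn\frac gR=4s^2\frac T\ell$. Hence
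\begin{equation}\label{form}
\langle A\omega,\omega\rangle=\sum_i\Bigl(|\nabla w_i|^2-(\Theta+1)(\tau_i\cdot\nabla w_i)^2\Bigr)+4s^2\sum_i\Bigl((m+2)(e_i\cdot w_i)^2-|w_i|^2\Bigr).
\end{equation}
Since $F_0$ is invariant under rotations of the $\tilde x_i$ and $DF_0(0)=0$, the kernel contains the stated space. That space has dimension $2N-3$.

\emph{The spectral gap.} Write $w_i=r_ie_i+t_ie_i^\perp+\zeta_i$, where $e_i^\perp$ is $e_i$ turned through $\pi/2$ in the plane of the polygon and $\zeta_i\in\R^{N-2}$. Let $\hat c=\cos(\pi/n)$. The planar components of $\nabla w_i$ along and across $\tau_i$ are
\[
\varepsilon_i=s(r_{i+1}+r_i)+\hat c\,\nabla t_i,\qquad\vartheta_i=\hat c\,\nabla r_i-s(t_{i+1}+t_i).
\]
So \eqref{form} equals
\[
\sum_i\bigl(\vartheta_i^2-\Theta\varepsilon_i^2\bigr)+4s^2\sum_i\bigl((m+1)r_i^2-t_i^2\bigr)+\sum_i\bigl(|\nabla\zeta_i|^2-4s^2|\zeta_i|^2\bigr).
\]
We use the discrete Wirtinger inequality $\sum(\nabla f_i)^2\ge4s^2\sum f_i^2$, valid when $\sum f_i=0$, and the bound
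\[
|\omega|_2^2=\sum|\nabla w_i|^2+\frac{|\bar w|^2}n\le\sum\bigl(|\nabla w_i|^2+s^2|w_i|^2\bigr).
\]

First let $r$ and $\zeta$ be constant and $\sum t_i=0$. This subspace has dimension $n+N-2$. On it,
\[
\sum\varepsilon_i^2=4s^2\sum r_i^2+\hat c^2\sum(\nabla t_i)^2,\qquad\sum\vartheta_i^2\le4s^2\sum t_i^2 .
\]
Therefore
\[
\langle A\omega,\omega\rangle\le-(\Theta-m-1)\sum\varepsilon_i^2-4s^2\sum|\zeta_i|^2\le-c|\omega|_2^2 .
\]

Next let $\varepsilon_i=0$ for all $i$, let $\sum t_i=0$, and let $\zeta$ have no Fourier modes $0,\pm1$. This subspace has dimension at least $n-1+(N-2)(n-3)$. Summing the $\varepsilon_i$ gives $\sum r_i=0$. Applying Wirtinger's inequality to $t$ and to $r$,
\[
4s^2\hat c^2\sum t_i^2\le\hat c^2\sum(\nabla t_i)^2=s^2\Bigl(4\sum r_i^2-\sum(\nabla r_i)^2\Bigr)\le4s^2\hat c^2\sum r_i^2 .
\]
Also $\sum|\nabla\zeta_i|^2\ge4\sin^2(2\pi/n)\sum|\zeta_i|^2\ge8s^2\sum|\zeta_i|^2$. Therefore
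\[
\langle A\omega,\omega\rangle\ge\sum\vartheta_i^2+2ms^2\sum(r_i^2+t_i^2)+\frac12\sum|\nabla\zeta_i|^2\ge c|\omega|_2^2 .
\]

The three dimensions add up to at least $Nn$. By the min-max principle, the kernel is exactly as stated, and all other eigenvalues have modulus at least some fixed $c_0\in(0,1)$.

\emph{The $\ell^\infty$ bound.} Write $A=\mathcal D+\mathcal K$, where $\mathcal D$ is block diagonal with blocks $\Id-(\Theta+1)\tau_i\otimes\tau_i$. These blocks have eigenvalues $1$ and $-\Theta$. Since $\nabla w_i$ differs from $\omega_i$ by the mean of $\omega$, \eqref{form} and \eqref{coord} give
\[
|\langle\mathcal K\omega,\omega'\rangle|\le\frac{C\ell}n|\omega|_1|\omega'|_1,\qquad\text{so that}\qquad|\mathcal K\omega|_\infty\le\frac{C\ell}{\sqrt n}|\omega|_2 .
\]
In particular, the spectrum of $A$ lies in $[-C\ell,C\ell]$. Enclose its positive and negative parts by rectangles $\mathcal C_\pm\subset\mathbb C$ of perimeter $O(\ell)$, at distance at least $c_0/2$ from $0$ and from the spectra of $A$ and $\mathcal D$. For $z\in\mathcal C_\pm$,
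\[
(z-A)^{-1}=(z-\mathcal D)^{-1}+(z-\mathcal D)^{-1}\mathcal K(z-A)^{-1}.
\]
Here $(z-\mathcal D)^{-1}$ is uniformly bounded on $\ell^\infty$, and $|(z-A)^{-1}f|_2\le C\sqrt n|f|_\infty$. Hence $|(z-A)^{-1}f|_\infty\le C\ell|f|_\infty$. The lemma follows from
\[
A^{-1}\Pi_\pm=\frac1{2\pi i}\int_{\mathcal C_\pm}(z-A)^{-1}\frac{dz}z .\qedhere
\]
\end{proof}

\end{document}
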